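\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\YM}{\mathrm{YM}}
\newcommand{\delbar}{\overline{\partial}}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{A one-loop exact formula for two-dimensional Yang--Mills theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compare the Yang--Mills measure on the plane and on the sphere with its Feynman expansion in the holomorphic gauge, for every compact connected group and all rectifiable Wilson loops.
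On the plane the two differ by a single one-loop term, which amounts to a constant background field given by the Weyl vector.
On the sphere the Feynman series converges for every coupling and equals the zero-instanton sector of the exact theory.
It is therefore the asymptotic expansion of the exact expectation, a statement previously proved for simple closed curves.
Every other instanton sector is also given by a convergent series.
\end{abstract}

\tableofcontents

Two-dimensional Yang--Mills theory is one-loop exact in the holomorphic gauge, and as a result its Feynman expansion can be compared with its exact solution for every Wilson loop.
This is a rare nonabelian gauge theory in which both sides of such a comparison are defined.
The exact theory is a probability measure built from heat kernels \cite{Driver,Sengupta,Levy1}.
The expansion is a sum over chord diagrams, with the propagator of Wu, Mandelstam, and Leibbrandt \cite{Wu,Mandelstam,Leibbrandt}.
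On the plane they disagree at second order.
On the sphere they have long been expected to agree up to instanton corrections.
Nguyen \cite{Nguyen1} proved this for simple closed curves, and to our knowledge the problem has remained open for general loops.

Our result has a parallel in the work of Gwilliam and Williams \cite{GW}.
They regard Chern--Simons theory as a deformation of a partly holomorphic BF theory and fix the gauge suited to the undeformed theory.
Only trees and wheels then survive, and in the presence of a boundary the wheels shift the level.
Trees and wheels also appear in Yang--Mills theory.
Here the trees show that the expansion depends only on the areas cut out by the loops.
The wheels contribute at infinity, where they shift the value of the $B$-field by the Weyl vector $\rho$.

The central result is Theorem~\ref{thm: plane}.
On the plane with coupling $\lambda$, it says that the exact expectation of any Wilson observable is the absolutely convergent Feynman series with
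\[
\text{propagator}\quad \frac{\lambda}{4\pi}\,\frac{\bar z-\bar z'}{z-z'}\,dz\,dz'
\qquad\text{and background}\quad \frac{\lambda}{2}\,\rho\,\bar z\,dz .
\]
The traditional series omits the background, and this accounts for the whole discrepancy.

In Section~\ref{sec: sphere} we pass to the sphere.
There the exact expectation is a sum over a lattice of backgrounds, and the Feynman series is the corresponding integral.
Poisson summation gives Theorem~\ref{thm: sphere}: the two agree up to an exponentially small error, which we expand in instantons.
We do not treat surfaces of positive genus, where one must also integrate over a moduli space of flat connections.

\subsection{Comparison with earlier work}

The discrepancy on the plane was found by Bassetto, De Biasio, and Griguolo \cite{BDG}.
Staudacher and Krauth \cite{SK} summed the series for a circle, and Bassetto and Griguolo \cite{BG} recognized the sum as the zero-instanton sector on a large sphere.
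The same identification for arbitrary loops is assumed in the study of supersymmetric Wilson loops in four dimensions \cite{DGRT,Pestun}.
Nguyen \cite{Nguyen1} made the comparison a mathematical problem.
Besides settling it for simple closed curves, he showed that on the sphere the holomorphic and Coulomb gauges give the same series, independent of the gauge-fixing metric.
Wherever that theorem applies, ours thus identifies the Coulomb series as well.
In \cite{Nguyen2} he proved an area law on the plane, for simple curves and to second order.

Several ingredients are classical.
Section~\ref{sec: areas} uses Schlesinger's equations \cite{Schlesinger}.
For a simple loop, Theorem~\ref{thm: plane} reduces to Kirillov's character formula, as in the wrapping construction of Dooley and Wildberger \cite{DW}.
The Duflo function is known to arise from Knizhnik--Zamolodchikov monodromy \cite{AET,AN}.
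Lemma~\ref{lmm: face} is a relative of those results, though we prove it directly.
Lattice sums over the $B$-field and their Poisson resummation appear in \cite{Witten,BT,GM}.
What is new is the identity between the exact theory and the holomorphic gauge for arbitrary loops.

\section{The classical theory and its exact quantization}

Let $K$ be a nontrivial compact connected Lie group with Lie algebra $\fk$, and let $G$ and $\fg$ be their complexifications.
Fix an invariant inner product on $\fk$, with orthonormal basis $(e_a)$, and extend it bilinearly to $\fg$.
We use it to identify $\fk$ with its dual.
An area form on a surface is denoted by $\mu$, and the coupling constant enters by replacing $\mu$ with $\lambda\mu$.

\subsection{Yang--Mills theory as a deformation}

This subsection is motivation, and no proof depends on it.
Split a connection as $\alpha+\beta$, with $\alpha$ of type $(0,1)$ and $\beta$ of type $(1,0)$.
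The first-order Yang--Mills action is
\[
i\int\langle B,\delbar\beta+[\alpha,\beta]\rangle
\;+\;i\int\langle B,\partial\alpha\rangle
\;+\;\frac12\int\langle B,B\rangle\,\mu .
\]
The first term is a holomorphic theory of BF type.
The other two deform it without involving $\beta$, as the Chern--Simons term does in \cite{GW}.
In the gauge $\alpha=0$ the action is quadratic, and $\delbar\beta$ becomes white noise of intensity $\mu$.

Now concentrate the area at finitely many points.
Then $\beta$ is a Fuchsian connection with Gaussian residues.
The logarithm of a holonomy is a series of iterated brackets of the residues, that is, a sum of trees.
Joining a leaf of a tree to its root gives a trace in the adjoint representation, that is, a wheel.
On the plane one parameter remains free, the value $\xi$ of $B$ at infinity.
We will see that the wheels determine it.

\subsection{Wilson observables}

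For a $\fg$-valued $1$-form $A$ along a path $\gamma$, let $\hol_\gamma(A)$ be the final value of the solution of $\dot U=U\,A(\dot\gamma)$ with $U(0)=1$.

\begin{dfn}
A \emph{Wilson observable} is a function
\[
W(A)=f\big(\hol_{\gamma_1}(A),\dots,\hol_{\gamma_r}(A)\big),
\]
where the $\gamma_k$ are Lipschitz loops in $\CC$ based at a point $z_0$, and $f$ is a regular function on $G^r$ invariant under simultaneous conjugation.
It is \emph{tame} if the loops are edge paths in a finite connected graph $\Gamma$ embedded in $\CC$ with piecewise smooth edges.
\end{dfn}

Products of traces along closed curves are of this form, since each curve may be joined to $z_0$ by a path.
Until Section~\ref{sec: rough} all loops are piecewise smooth.

\subsection{The exact theory}

Fix a Cartan subalgebra $\ft\subset\fk$ and positive roots $\alpha$, normalized so that $\ad_X$ has eigenvalues $\pm i\alpha(X)$ for $X\in\ft$.
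Let $\rho$ be half their sum and $n$ their number.
Let $P$ be the weight lattice of $K$, and put $D(\xi)=\prod_{\alpha>0}\langle\alpha,\xi\rangle$.
A dominant weight $\kappa$ has character $\chi_\kappa$, dimension $d_\kappa=D(\kappa+\rho)/D(\rho)$, and Casimir $c_\kappa=|\kappa+\rho|^2-|\rho|^2$.
The heat kernel of $\frac12\Delta$ on $K$ is
\[
p_t=\sum_\kappa d_\kappa\, e^{-tc_\kappa/2}\chi_\kappa .
\]

Let $W$ be tame, and let $\mu$ be a finite measure on $\CC$ of total mass $T$.
Let $F_1,\dots,F_m$ be the bounded faces of $\Gamma$, let $F_0$ be the unbounded face, and put $t_k=\mu(F_k)$.
Assign an element $h_e\in K$ to each edge, and let $h_\partial$ be the counterclockwise holonomy around the outer boundary of $\Gamma$.
The exact expectations on the plane and on the sphere $\CC\cup\{\infty\}$ are
\begin{equation}\label{exact}
\YM_\CC(W)=\int W(h)\prod_{k=1}^m p_{t_k}(h_{\partial F_k})\prod_e dh_e,
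\qquad
\YM_{S^2}(W)=\frac{\YM_\CC\big(W\,p_{t_0}(h_\partial)\big)}{p_T(1)} .
\end{equation}
These are the standard formulas of \cite{Driver,Sengupta,Levy1}.

A \emph{lasso} around a point $w$ follows a path, its \emph{tail}, from $z_0$ almost to $w$, circles $w$ once counterclockwise, and returns along the tail.
Pick points $w_k\in F_k$ and lassos $\ell_1,\dots,\ell_m$ around them whose tails are embedded and meet only at $z_0$.
They freely generate $\pi_1(\CC\setminus\{w_1,\dots,w_m\})=\pi_1(\Gamma)$.
So we may rewrite $W$ as an invariant regular function $f$ of their holonomies.

\begin{lmm}\label{lmm: lasso}
With $\Delta_k$ the Laplacian in the $k$th variable,
\[
\YM_\CC(W)=\Big(\exp\big(\tfrac12\textstyle\sum_k t_k\Delta_k\big)f\Big)(1,\dots,1).
\]
\end{lmm}

\begin{proof}
A spanning tree gives a free basis of $\pi_1(\Gamma)$ whose holonomies are independent and Haar distributed under $\prod dh_e$.
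The same is then true of every free basis, because Nielsen transformations preserve Haar measure.
The lasso $\ell_k$ is conjugate to $\partial F_k$, and $p_t$ is a class function.
Hence under \eqref{exact} the lasso holonomies are independent, with densities $p_{t_k}$.
Finally, $f$ lies in a finite-dimensional space preserved by the $\Delta_k$, so the exponential makes sense and is entire in the $t_k$.
\end{proof}

\section{The holomorphic gauge and its Feynman series}

In this section we define the perturbative expectations and show that they converge.

\subsection{The propagator}

For $w\in\CC$ put
\[
\omega_w=\frac{dz}{2\pi i\,(z-w)} .
\]
Let $\mu$ be a finite positive measure on $\CC$ that either has a bounded density or consists of finitely many atoms off the loops.
Define a $1$-form and a propagator by
\begin{equation}\label{aC}
a_\mu=\int\omega_w\,\mu(dw),\qquad C_\mu=\int\omega_w\boxtimes\omega_w\,\mu(dw).
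\end{equation}
In terms of the Cauchy transform $u(z)=\int (z-w)^{-1}\mu(dw)$, partial fractions give
\begin{equation}\label{closed form}
a_\mu=\frac{u(z)\,dz}{2\pi i},\qquad
C_\mu=\frac1{4\pi^2}\,\frac{u(z)-u(z')}{z-z'}\,dz\,dz' .
\end{equation}

For the plane we take $\mu$ to be $\lambda$ times Lebesgue measure on a disc centered at $0$ that contains the loops.
Then $u=\lambda\pi\bar z$ on the disc, so $C_\mu$ and $i\rho\,a_\mu$ are the propagator and the background displayed in the introduction.

On the sphere the white noise $\delbar\beta$ must have total integral zero, and the propagator is
\begin{equation}\label{sphere prop}
C^{S}_\mu=C_\mu-\frac1T\,a_\mu\boxtimes a_\mu .
\end{equation}
For the round form $\mu=(1+|z|^2)^{-2}dx\,dy$ we have $T=\pi$ and $u=\pi\bar z/(1+|z|^2)$, so
\[
C^S_\mu=\frac1{4\pi}\,\frac{1}{(1+|z|^2)(1+|z'|^2)}\,\frac{\bar z-\bar z'}{z-z'}\,dz\,dz' .
\]
Up to the normalization of the area, this is the propagator of \cite{DGRT,Nguyen1}.

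\subsection{Summing the diagrams}

Let $I$ be the disjoint union of the parameter intervals of the loops.
We pull forms back to $I$ or to $I\times I$, and we write $\|\cdot\|$ for the $L^1$ norm.
Since $f$ is a matrix coefficient of a tensor product of representations, the Dyson series gives
\[
W(A)=\sum_{N\ge0}\int_{I^N}H_N(s_1,\dots,s_N)\big(A(s_1),\dots,A(s_N)\big).
\]
Here $H_N$ is symmetric and multilinear, of norm at most $c^{N+1}/N!$, where $c$ depends only on $f$ and $K$.

\begin{dfn}
Let $C\in L^1(I\times I)$ be symmetric and let $b\in L^1(I;\fg)$.
The \emph{Feynman series} $\langle W\rangle_{C,b}$ with propagator $C$ and background $b$ is obtained from the Dyson series by summing over all ways to pair off some of the $N$ inputs.
Each pair receives $C\sum_a e_a\otimes e_a$, and each remaining input receives $b$.
\end{dfn}

\begin{lmm}\label{lmm: converge}
The Feynman series converges absolutely.
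It is a holomorphic function of $(C,b)$, and
\[
|\langle W\rangle_{C,b}|\le c'\exp\big(c'\|C\|+c'\|b\|\big)
\]
with $c'$ depending only on $f$ and $K$.
If $b'$ is a finite-dimensional centered Gaussian form with bilinear covariance $C'\sum_a e_a\otimes e_a$, then
\begin{equation}\label{wick}
\EE\,\langle W\rangle_{C,\,b+b'}=\langle W\rangle_{C+C',\,b}.
\end{equation}
\end{lmm}

\begin{proof}
There are $N!/(2^p\,p!\,q!)$ ways to form $p$ pairs and leave $q=N-2p$ inputs unpaired.
So the series is dominated by
\[
c\sum_{p,q}\frac{\big(\tfrac12c^2\dim\fk\,\|C\|\big)^p}{p!}\,\frac{(c\|b\|)^q}{q!}.
\]
This proves the first claims.
Equation \eqref{wick} is Wick's theorem applied term by term, and the same majorant allows us to exchange the sum and the expectation.
\end{proof}

All the series that interest us are values or averages of a single function.

\begin{dfn}
For $\xi\in\fg$, put $R_\mu(\xi)=\langle W\rangle_{C_\mu,\;i\xi a_\mu}$.
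\end{dfn}

The function $R_\mu$ is entire.
It is $K$-invariant because $f$ and $\sum_a e_a\otimes e_a$ are.
The traditional series on the plane is $R_\mu(0)$.

\subsection{Recollections about Gaussians and characters}

Suppose $\mu=\sum_k t_k\delta_{w_k}$, and put $t=\sum_k t_k$.
Let $X_k\in\fk$ be independent centered Gaussians with covariance $t_k\sum_a e_a\otimes e_a$, and set
\[
A_X=\sum_k X_k\,\omega_{w_k},\qquad \Phi=\sum_k X_k .
\]
The connection $A_X$ is flat away from the atoms.
The function $W(A_X)$ is entire in $X$ and grows at most exponentially.
Using \eqref{wick} and then shifting each $X_k$ by $it_k\xi$, we obtain for $\xi\in\fk$
\begin{equation}\label{atomic}
R_\mu(\xi)=\EE\,W(A_X+i\xi a_\mu)=e^{t|\xi|^2/2}\;\EE\big[e^{i\langle\xi,\Phi\rangle}\,W(A_X)\big].
\end{equation}

Let $j$ be the invariant entire function on $\fg$ whose restriction to $\ft$ is
\[
j(X)=\prod_{\alpha>0}\frac{\sin(\alpha(X)/2)}{\alpha(X)/2}.
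\]
Near the origin, with $B_{2p}$ the Bernoulli numbers,
\begin{equation}\label{log j}
\log j(X)=\sum_{p\ge1}\frac{B_{2p}}{4p\,(2p)!}\,\tr\big(\ad_X^{2p}\big).
\end{equation}
Kirillov's character formula \cite{Kirillov} states that for $X\in\fk$
\begin{equation}\label{kirillov}
j(X)\,\chi_\kappa(e^X)=d_\kappa\int_K e^{i\langle\Ad_g(\kappa+\rho),X\rangle}\,dg .
\end{equation}
The case $\kappa=0$ shows that $\Delta j=-|\rho|^2j$ for the flat Laplacian on $\fk$.
Averaging \eqref{atomic} over the orbit of $\kappa+\rho$ gives
\begin{equation}\label{orbit}
d_\kappa\,R_\mu(\kappa+\rho)=e^{t|\kappa+\rho|^2/2}\;\EE\big[j(\Phi)\,\chi_\kappa(e^\Phi)\,W(A_X)\big].
\end{equation}
By \eqref{log j}, the background $\rho$ is thus the same as an insertion of the exponential of a sum of wheels.

\section{Only the areas matter}\label{sec: areas}

The exact theory sees $\mu$ only through the areas of the faces.
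The Feynman series has the same property.

\begin{prp}\label{prp: areas}
If $W$ is tame, then $R_\mu$ depends on $\mu$ only through the masses $t_1,\dots,t_m$ of the bounded faces.
\end{prp}

In particular we may put the whole area of each bounded face at one point, and discard the rest.
The proof rests on the following lemma.

\begin{lmm}\label{lmm: move}
For atomic $\mu$, the function $R_\mu$ does not change when the atoms move continuously, provided they stay distinct and off the loops.
\end{lmm}

Since $A_X$ is flat, we may also deform the loops so that they stay out of the way of the moving atoms.

\begin{proof}
Fix $k$, and consider the infinitesimal gauge transformation $\theta=X_k/\big(2\pi i(z-w_k)\big)$, which is regular along the loops.
Direct computation gives
\[
d\theta=-\frac{\partial A_X}{\partial w_k},\qquad
[A_X,\theta]=\sum_{l\ne k}\frac{[X_l,X_k]\,(\omega_{w_l}-\omega_{w_k})}{2\pi i\,(w_l-w_k)} .
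\]
The variation $d\theta+[A_X,\theta]$ conjugates all the holonomies by the same element, so it does not change $W$.
Therefore
\[
\frac{\partial}{\partial w_k}W(A_X)=\sum_{l\ne k}\frac{V_{kl}\,W(A_X)}{2\pi i\,(w_l-w_k)},
\]
where $V_{kl}$ is the real vector field that changes $X_l$ by $[X_l,X_k]$ and $X_k$ by $[X_k,X_l]$.

This vector field preserves $\Phi$ and each $|X_l|^2$.
It is divergence-free because $\tr\ad=0$.
Hence it preserves the Gaussian measure, and integration by parts gives
\[
\EE\big[e^{i\langle\xi,\Phi\rangle}\,V_{kl}W(A_X)\big]=0 .
\]
The exponential bounds on $W(A_X)$ and its derivatives justify this step and the differentiation under $\EE$.The right side of \eqref{atomic} is holomorphic in $w_k$ and has derivative zero, so it is locally constant.
The claim extends from $\xi\in\fk$ to $\xi\in\fg$ by analyticity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp: areas}]
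The map $w\mapsto\omega_w\in L^1(I)$ is continuous off $\Gamma$ and tends to zero at infinity.
Suppose first that $\mu$ is atomic.
By Lemma~\ref{lmm: move}, we may move all the atoms of each bounded face toward a chosen point of that face, and those of $F_0$ toward infinity, without changing $R_\mu$.
By Lemma~\ref{lmm: converge} we may pass to the limit.
So $R_\mu=R_{\mu_0}$, where $\mu_0=\sum_{k=1}^m t_k\delta_{w_k}$.

Now suppose $\mu$ has a bounded density.
Near $\Gamma$ we have $\|\omega_w\|=O\big(1+|\log\operatorname{dist}(w,\Gamma)|\big)$, which is square integrable.
So the integrals \eqref{aC} converge in $L^1$, and they are limits of the corresponding sums for atomic measures with the same mass in each bounded face.
Lemma~\ref{lmm: converge} again gives $R_\mu=R_{\mu_0}$.
\end{proof}

\section{The one-loop correction}

We can now compare the two theories on the plane.

\begin{thm}\label{thm: plane}
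For every tame Wilson observable,
\[
\YM_\CC(W)=R_\mu(\rho).
\]
More generally, if $\kappa$ is a dominant weight and $t=t_1+\dots+t_m$, then
\[
\YM_\CC\big(W\,\chi_\kappa(h_\partial)\big)=d_\kappa\,e^{-tc_\kappa/2}\,R_\mu(\kappa+\rho).
\]
\end{thm}

In words, the trees are computed by the Gaussian theory, and the wheels \eqref{log j} are the only correction.
By Lemma~\ref{lmm: lasso}, we must show that $R_\mu(\rho)$ solves a heat equation in each area.
To do so we add a face of infinitesimal area and move it far away.
From there the other atoms look like a single pole with residue $\Phi$, and the answer can be computed.

Given atoms $w_1,\dots,w_m$, lassos around them with disjoint tails, and an invariant regular function $f$ on $G^m$, write
\begin{equation}\label{J}
J(t_1,\dots,t_m;f)=R_\mu(\rho)=e^{t|\rho|^2/2}\;\EE\big[j(\Phi)\,f(\hol_{\ell_1}A_X,\dots,\hol_{\ell_m}A_X)\big].
\end{equation}
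This function is entire in the $t_k$, by Lemma~\ref{lmm: converge}.
Each of its Taylor coefficients involves only finitely many homogeneous components in $X$ of the integrand.
We may therefore compute with formal power series in $X$.

\subsection{The wheels}

\begin{lmm}\label{lmm: wheel}
For $v\in\fg$, as formal power series in $\Phi$,
\[
\frac1{2\pi i}\int_0^1\tr\big(\ad_v\,s^{\ad_\Phi/2\pi i}\big)\,\frac{ds}{s-1}=-\langle\nabla\log j(\Phi),v\rangle .
\]
\end{lmm}

\begin{proof}
The term of degree zero vanishes because $\tr\ad_v=0$.
For $N\ge1$ we have $\int_0^1(\log s)^N\,ds/(s-1)=(-1)^{N+1}N!\,\zeta(N+1)$.
So the term of degree $N$ is
\[
(-1)^{N+1}\,\frac{\zeta(N+1)}{(2\pi i)^{N+1}}\cdot\frac1{N+1}\,\partial_v\tr\big(\ad_\Phi^{N+1}\big).
\]
The trace vanishes when $N+1$ is odd, since $\ad_\Phi$ is antisymmetric.
When $N+1=2p$, Euler's formula gives $\zeta(2p)/(2\pi i)^{2p}=-B_{2p}/\big(2\,(2p)!\big)$.
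Now compare with \eqref{log j}.
\end{proof}

\subsection{Adding a small face}

\begin{lmm}\label{lmm: face}
Let $\ell_1,\dots,\ell_m,\ell$ be lassos with disjoint tails around atoms $w_1,\dots,w_m,w$ of masses $t_1,\dots,t_m,\epsilon$.
Let $f$ be an invariant regular function on $G^{m+1}$.
Then
\[
\frac{\partial}{\partial\epsilon}\Big|_{\epsilon=0}J(t_1,\dots,t_m,\epsilon;f)
=\frac12\,J\big(t_1,\dots,t_m;\,(\Delta_{m+1}f)(\,\cdot\,,1)\big).
\]
\end{lmm}

\begin{proof}
Let $Y$ be the Gaussian variable at $w$.
We keep the notation $A_X$, $\Phi$, and $t$ for the first $m$ atoms.
Let $\Psi(X,Y)$ be the value of $f$ on the lasso holonomies of $A_X+Y\omega_w$.
Differentiating \eqref{J} in $\epsilon$ applies $\frac12(\Delta_Y+|\rho|^2)$ to $j(\Phi+Y)\Psi$.
Since $\Delta j=-|\rho|^2j$, the left side of the lemma equals
\begin{equation}\label{derivative}
\tfrac12\,e^{t|\rho|^2/2}\;\EE\Big[j(\Phi)\,\big(\Delta_Y\Psi+2\langle\nabla\log j(\Phi),\nabla_Y\Psi\rangle\big)\big|_{Y=0}\Big].
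\end{equation}

We now move $w$ away.
Choose $L_0$ so that $\ell_1,\dots,\ell_m$ and their atoms lie in $|z|<L_0/2$.
The tails are disjoint, so we can drag $w$ to $L_0$ without crossing any lasso, lengthening its tail as we go.
We then drag it along the real axis to a point $L\gg L_0$.
Its tail $\tau$ becomes a fixed path $\tau_0$ followed by the segment $[L_0,L]$.
By Lemma~\ref{lmm: move}, the quantity \eqref{derivative} has not changed.

Call a power series in $X$ \emph{moderate} if each homogeneous component is $O(\log^M L)$ for some $M$.
Call it \emph{negligible} if each component is $O(L^{-1}\log^M L)$ for some $M$.
A moderate series times a negligible one is negligible.
We write $\approx$ for equality up to a negligible series.

On the lassos $\ell_1,\dots,\ell_m$ we have $\omega_L=O(L^{-1})$, so the $Y$-derivatives of their holonomies are negligible.
To expand the holonomy of $\ell$, let $U(z)$ be the holonomy of $A_X$ along $\tau$ from $z_0$ to $z$.
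It is moderate, uniformly in $z$, and it extends holomorphically to a neighborhood of $L$.
The gauge transformation by $U^{-1}$ turns $A_X+Y\omega_L$ into $y(z)\,\omega_L$, where $y(z)=\Ad_{U(z)}Y$.
It does not change the holonomy of $\ell$.

That holonomy is the holonomy around a circle of small radius $\delta$, conjugated by the transport along the tail.
To second order in $Y$, the logarithm of the former is $y(L)+O(\delta)$.
To first order, the latter is $1+\int y\,\omega_L$.
Letting $\delta\to0$, we find
\begin{equation}\label{lasso expansion}
\log\hol_\ell=y(L)+\frac1{2\pi i}\int_\tau\frac{[y(z),y(L)]}{z-L}\,dz+O(Y^3).
\end{equation}
The integral converges because the bracket vanishes at $z=L$.

Put $\phi(Z)=f(\hol_{\ell_1}A_X,\dots,\hol_{\ell_m}A_X,e^Z)$, and let $v=\Ad_{U(L)}^{-1}\nabla\phi(0)$, which is moderate.
The map $\Ad_{U(L)}$ is orthogonal, and $\sum_a\langle v,[ge_a,e_a]\rangle=\tr(\ad_v\,g)$ for any endomorphism $g$ of $\fg$.
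So the chain rule and \eqref{lasso expansion} give, at $Y=0$,
\begin{equation}\label{chain}
\nabla_Y\Psi\approx v,\qquad
\Delta_Y\Psi\approx\Delta\phi(0)+2Q,\qquad
Q=\frac1{2\pi i}\int_\tau\tr\big(\ad_v\,\Ad_{U(L)^{-1}U(z)}\big)\,\frac{dz}{z-L}.
\end{equation}

It remains to evaluate $Q$.
The path $\tau_0$ contributes a negligible amount, since $1/(z-L)=O(L^{-1})$ there.
On $[L_0,L]$ we have $A_X=\Phi\,\omega_0+O(z^{-2})\,dz$.
The component of degree $N$ of $\Ad_{U(L)^{-1}U(z)}$ is an $N$-fold iterated integral of $A_X$ between $z$ and $L$.
It therefore differs from the same component of $(z/L)^{\ad_\Phi/2\pi i}$ by
\[
O\Big(\big(z^{-1}-L^{-1}\big)\log^{N-1}L\Big).
\]
Dividing by $L-z$ gives $O\big((zL)^{-1}\log^{N-1}L\big)$, whose integral over $[L_0,L]$ is negligible.

Now substitute $z=Ls$.
The missing range $0<s<L_0/L$ is negligible as well, so Lemma~\ref{lmm: wheel} yields
\[
Q\approx-\langle\nabla\log j(\Phi),v\rangle .
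\]
By \eqref{chain}, the wheels in $Q$ cancel the second term of \eqref{derivative}, and what remains is $\Delta\phi(0)$ up to a negligible series.
Let $L\to\infty$ in each Taylor coefficient in the $t_k$.
Since $\Delta\phi(0)$ is the value of $(\Delta_{m+1}f)(\,\cdot\,,1)$ on the holonomies of $A_X$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: plane}}

By Proposition~\ref{prp: areas}, we may assume $\mu=\sum_{k=1}^m t_k\delta_{w_k}$.
Writing $W$ in terms of lassos, we then have $R_\mu(\rho)=J(t_1,\dots,t_m;f)$.

Increase $t_k$ by $\epsilon$.
By Lemmas~\ref{lmm: move} and~\ref{lmm: converge}, this has the same effect as adding an atom $w$ of mass $\epsilon$ inside the circle of $\ell_k$.
The lasso $\ell_k$ is then homotopic to a product $\ell_k'\ell$ of lassos around $w_k$ and $w$, and all the tails can be kept disjoint.
Apply Lemma~\ref{lmm: face} to the function $f(h_1,\dots,h_kh,\dots,h_m)$.
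Its Laplacian in $h$ at $h=1$ is $\Delta_kf$, so
\[
\frac{\partial}{\partial t_k}J(t_1,\dots,t_m;f)=\frac12\,J(t_1,\dots,t_m;\Delta_kf).
\]
Also $J(0,\dots,0;f)=f(1,\dots,1)$.
Since $\Delta_kf$ is again invariant and regular, these equations determine the Taylor series of $J$.
It is the series in Lemma~\ref{lmm: lasso}, and both functions are entire.
This proves the first formula.

For the second, note that the outer boundary of $\Gamma$ is freely homotopic, in the complement of the atoms, to a circle of arbitrarily large radius.
As the radius grows, the holonomy of $A_X$ around that circle tends to $e^\Phi$.
So the observable $\chi_\kappa(h_\partial)$ takes the value $\chi_\kappa(e^\Phi)$ on $A_X$.
Applying the first formula to $W\chi_\kappa(h_\partial)$ gives
\[
\YM_\CC\big(W\chi_\kappa(h_\partial)\big)=e^{t|\rho|^2/2}\;\EE\big[j(\Phi)\,\chi_\kappa(e^\Phi)\,W(A_X)\big],
\]
and \eqref{orbit} finishes the proof.\qed

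\begin{rmk}
Here is a check at second order.
Let $K$ be simple, and let $W$ be $\chi_\kappa/d_\kappa$ of the holonomy around a simple loop of area $t$.
By \eqref{atomic}, $R_\mu(\xi)=\EE\,\chi_\kappa(e^{X+it\xi})/d_\kappa$, where $X$ has variance $t$.
At $\xi=0$ the coefficient of $t^2$ is $c_\kappa^2/8-c_\kappa c_{\ad}/48$, whose second term is the known discrepancy.
The background $\rho$ adds $c_\kappa|\rho|^2/(2\dim\fk)$.
By the Freudenthal--de Vries formula $|\rho|^2=c_{\ad}\dim\fk/24$, the total is $c_\kappa^2/8$, in agreement with the exact value $e^{-tc_\kappa/2}$.
\end{rmk}

\section{The sphere}\label{sec: sphere}

Let $\mu$ now be a smooth area form on $\CC\cup\{\infty\}$, of total area $T$.
We restore the coupling by using the area form $\lambda\mu$.
The Feynman series in the holomorphic gauge is
\[
W^{\rm pert}(\lambda)=\langle W\rangle_{\lambda C^S_\mu,\,0}.
\]
It is an entire function of $\lambda$, by Lemma~\ref{lmm: converge}.

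Let $\Lambda\subset\ft$ be the kernel of the exponential map, and let $\nu_0$ be a shortest nonzero element.
Each $\nu\in\Lambda$ labels a classical solution $-\nu a_\mu/T$ of constant curvature.
With $\eta$ a standard Gaussian vector in $\ft$, define the contribution of that solution by
\begin{equation}\label{Znu}
Z_\nu(W;\lambda)=e^{i\langle\rho,\nu\rangle}\;\EE\Big[D\big(\sqrt{\lambda T}\,\eta+i\nu\big)^2\;
\langle W\rangle_{\lambda C_\mu,\;(i\sqrt{\lambda T}\eta-\nu)\,a_\mu/T}\Big].
\end{equation}
The prefactor is $\pm1$, because $2\rho\in P$.
By Lemma~\ref{lmm: converge} and the symmetry $\eta\mapsto-\eta$, this function is also entire in $\lambda$.

\begin{thm}\label{thm: sphere}
Let $W$ be a tame Wilson observable.
For every $\lambda>0$,
\begin{equation}\label{instantons}
\YM_{S^2}(W)=\frac{\sum_{\nu\in\Lambda}e^{-|\nu|^2/2\lambda T}\,Z_\nu(W;\lambda)}{\sum_{\nu\in\Lambda}e^{-|\nu|^2/2\lambda T}\,Z_\nu(1;\lambda)},
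\qquad
W^{\rm pert}(\lambda)=\frac{Z_0(W;\lambda)}{Z_0(1;\lambda)} .
\end{equation}
Consequently, as $\lambda\to0^+$,
\[
\YM_{S^2}(W)=W^{\rm pert}(\lambda)+O\big(\lambda^{-n}e^{-|\nu_0|^2/2\lambda T}\big).
\]
\end{thm}

So the Feynman series is exactly the zero-instanton sector, and it is the asymptotic expansion of the exact expectation to all orders.

\subsection{Proof of Theorem~\ref{thm: sphere}}

Write $R=R_{\lambda\mu}$, and define a Weyl-invariant function on $\ft$ by
\[
\varphi_W(\xi)=D(\xi)^2\,e^{-\lambda T|\xi|^2/2}\,R(\xi).
\]
By Lemma~\ref{lmm: converge}, it extends to an entire function with Gaussian decay in every strip around $\ft$.

Expand the heat kernel of the outer face in \eqref{exact} into characters, and apply Theorem~\ref{thm: plane} to each term.
This gives
\[
p_{\lambda T}(1)\,\YM_{S^2}(W)=\sum_\kappa d_\kappa^2\,e^{-\lambda Tc_\kappa/2}\,R(\kappa+\rho).
\]
The regular elements of $\rho+P$ are the Weyl translates of the points $\kappa+\rho$, and $D$ vanishes at the other elements.
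Dividing by the same identity for $W=1$, we obtain
\begin{equation}\label{lattice}
\YM_{S^2}(W)=\sum_{\xi\in\rho+P}\varphi_W(\xi)\Big/\sum_{\xi\in\rho+P}\varphi_1(\xi).
\end{equation}

Next let $\xi$ be a centered Gaussian in $\fk$ with variance $1/\lambda T$.
The background $i\lambda\xi a_\mu$ then has covariance $-(\lambda/T)\,a_\mu\boxtimes a_\mu$.
By \eqref{wick} and \eqref{sphere prop}, $W^{\rm pert}(\lambda)=\EE\,R(\xi)$.
Weyl's integration formula turns this into
\begin{equation}\label{integral}
W^{\rm pert}(\lambda)=\int_\ft\varphi_W(\xi)\,d\xi\Big/\int_\ft\varphi_1(\xi)\,d\xi .
\end{equation}

The lattice $\Lambda$ is $2\pi$ times the dual of $P$.
By Poisson summation, the numerator of \eqref{lattice} is a constant multiple of
\[
\sum_{\nu\in\Lambda}e^{-i\langle\rho,\nu\rangle}\int_\ft e^{i\langle\nu,\xi\rangle}\varphi_W(\xi)\,d\xi .
\]
In the $\nu$th integral, shift the contour by putting $\xi=\eta/\sqrt{\lambda T}+i\nu/\lambda T$.
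The exponent becomes $-|\nu|^2/2\lambda T-|\eta|^2/2$.
The $\nu$th term is therefore $e^{-|\nu|^2/2\lambda T}Z_\nu(W;\lambda)$, up to a factor independent of $\nu$ and $W$.
Together with \eqref{integral}, this proves \eqref{instantons}.

For $0<\lambda\le1$, Lemma~\ref{lmm: converge} bounds $|Z_\nu(W;\lambda)|$ by $c\,e^{c|\nu|}$, with $c$ independent of $\lambda$ and $\nu$.
So the terms with $\nu\ne0$ add up to $O(e^{-|\nu_0|^2/2\lambda T})$.
On the other hand, $Z_0(1;\lambda)=(\lambda T)^n\,\EE[D(\eta)^2]$, and this expectation is positive.
The error estimate follows.\qed

\subsection{Rectifiable loops}\label{sec: rough}

A general rectifiable loop can cut the plane into infinitely many faces, so \eqref{exact} does not apply to it.
We use the following theorem of L\'evy, proved in \cite{Levy1} for compact surfaces and in \cite{Levy2} for the plane.
The Yang--Mills holonomy extends to all rectifiable loops, and it is continuous in probability when loops with a fixed base point converge uniformly and their lengths converge.

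The Feynman series needs no extension.
Where $\mu$ has a smooth density, its Cauchy transform $u$ is smooth.
So the coefficient of $C_\mu$ in \eqref{closed form} is bounded near the loops and continuous off the diagonal.

\begin{prp}
On the plane with a constant area form, the identity $\YM_\CC(W)=R_\mu(\rho)$ holds for all Wilson observables.
So does Theorem~\ref{thm: sphere}.
In particular, the planar expectation of any rectifiable Wilson loop is an entire function of the coupling.
\end{prp}

\begin{proof}
Replace each loop $\gamma$ by the polygon that interpolates it at $N$ equally spaced times.
The resulting observables are tame.
As $N\to\infty$, the polygons converge uniformly, and their velocities converge boundedly almost everywhere.
So their lengths converge, and by L\'evy's theorem so do the exact expectations.

The velocity of a Lipschitz path vanishes almost everywhere on each level set.
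Hence the set where $\gamma(s)=\gamma(s')$ is null for the measure $|\dot\gamma(s)||\dot\gamma(s')|\,ds\,ds'$, and likewise for two different loops.
By dominated convergence, the pullbacks of $C_\mu$ and $a_\mu$ converge in $L^1$.
Lemma~\ref{lmm: converge} shows that the functions $R_\mu$ converge, with a uniform exponential bound.
We may therefore pass to the limit in $\YM_\CC(W)=R_\mu(\rho)$ and in \eqref{lattice}.
The rest of the proof of Theorem~\ref{thm: sphere} does not use tameness.
\end{proof}

\end{document}
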